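\documentclass[letterpaper]{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
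\newcommand{\bx}{\mathbf{x}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fc}{\mathrm{fc}}

\title{A Short Proof of GOE Statistics for L\'evy Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Aggarwal, Lopatto, and Yau that L\'evy matrices have completely delocalized eigenvectors and GOE local statistics. A sampling argument yields a self-consistent equation for the diagonal resolvent entries directly on the scale $(\log N)^C/N$, and H\"older's inequality keeps its solutions away from the localized ones. The proof also removes the exceptions in the original statement. It applies at every energy if $\alpha\in[1,2)$, and at all sufficiently small energies for every $\alpha\in(0,1)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
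\tableofcontents

\section{Introduction}\label{s:intro}

A large real symmetric matrix with independent, identically distributed entries is expected to resemble the Gaussian Orthogonal Ensemble (GOE) in two respects. Its bulk eigenvectors should be spread over all coordinates, and its bulk eigenvalues should have the same local statistics. This is well understood when the entries have slightly more than two moments \cite{Agg,EY}.

Cizeau and Bouchaud \cite{CB} proposed to study the case in which the entries have tails of order $x^{-\alpha}$ with $\alpha\in(0,2)$, so that their variance is infinite. Such matrices are called \emph{L\'evy matrices}. In the form given to them by Tarquini, Biroli, and Tarzia \cite{TBT}, the predictions for this model are as follows.

\begin{description}
\item[A ($1\le\alpha<2$)] Complete delocalization and GOE statistics hold at every finite energy.
\item[B ($0<\alpha<1$)] They hold at energies $|E|<E_\alpha$, for some mobility edge $E_\alpha>0$. Beyond it, the eigenvectors are localized and the statistics are Poisson.
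\end{description}

The limiting spectral measure was identified by Ben Arous and Guionnet \cite{BAG} and studied further in \cite{BDG,BCC}. Bordenave and Guionnet \cite{BG1,BG2} proved local laws on intermediate scales, together with partial forms of delocalization and localization. Aggarwal, Lopatto, and Yau \cite{ALY} then proved complete delocalization and GOE statistics in two regimes: at nonzero energies for $\alpha\in(1,2)$, and at small energies for all $\alpha\in(0,2)$ outside an inexplicit countable set. Their method was developed further in \cite{ALM,Lou}. For $\alpha<1$, Aggarwal, Bordenave, and Lopatto \cite{ABL} gave an explicit criterion for a weaker form of delocalization, expressed through the limiting operator, and located the mobility edge for $\alpha$ near $0$ and $1$.

The proof in \cite{ALY} is long because it reaches the optimal scale indirectly. It first establishes a local law for a truncated matrix on scales above $N^{-1/2}$, with a separate argument for each regime. The one for small energies relies on a stability theorem from \cite{BG2} for an equation in a space of homogeneous functions, which is the source of the exceptional set. A Gaussian component is then added, and the isotropic law of \cite{BHY} gives resolvent bounds on scales near $N^{-1}$. Finally, these bounds are carried back to the L\'evy matrix by a comparison of high moments, iterated over scales.

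In this paper we prove the local law on the optimal scale directly, by one argument for both regimes. We recover the main theorems of \cite{ALY} and remove their exceptions, which gives prediction \textbf{A} in full. Let $\bG=(\bH-z)^{-1}$ be the resolvent of the L\'evy matrix, with $z=E+\ii\eta$. Its diagonal entries remain random as $N$ grows, so we study their empirical distribution $\mu$. The proof has three steps.

1. We delete $k=(\log N)^C$ rows and columns one at a time, and record the diagonal resolvent entry of each row just before its deletion. By exchangeability, these numbers are essentially a sample from $\mu$. Read in the reverse order, each is produced from a minor by the Schur complement formula and a fresh row. Two applications of Azuma's inequality therefore give a self-consistent equation for $\mu$ whenever $N\eta\gg k$.

2. We analyze the exact solutions of the limiting equation. The danger is that $\Im G_{jj}$ might degenerate to zero. H\"older's inequality bounds $\E|G_{jj}|^s$, for $s<\alpha$, by an explicit constant that does not depend on $z$. The holomorphic moment $\E(-\ii G_{jj})^s$ is determined by a scalar equation. When its real part is too large to be compatible with $G_{jj}$ being real, we obtain a lower bound on $\Im G_{jj}$. A compactness argument transfers this bound to finite $N$ and closes an induction on $\eta$. No stability estimate is needed.

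3. We replace the entries of $\bH$ smaller than $N^{-1/2}$ by a GOE matrix of the same variance. Since the resolvent bounds on the optimal scale are already available, the comparison is a single fourth order Taylor expansion. Universality then follows from the theorem of Landon, Sosoe, and Yau \cite{LSY} on Dyson Brownian motion with deterministic initial data. That theorem, which is also used in \cite{ALY}, is the only deep result that we quote.

Several ingredients come from earlier work. The limiting equation and its scalar reduction are from \cite{CB,BAG,BCC}. The role of $\E(\Im G_{jj})^{\alpha/2}$ and the Gaussian linearization of quadratic forms are from \cite{BG1,BG2}. The idea of bounding all $G_{jj}$ through the lower tail of such a form, and the replacement of the small entries by a GOE matrix, are from \cite{ALY}. The identity to which we apply H\"older's inequality is standard for operators on trees; see \cite{ASW}. The induction on $\eta$ is in the style of \cite{BKY}, the interpolation in the third step is that of \cite{KY}, and the use of the Schwarz lemma is familiar from free probability \cite{BB}. The points that we believe to be new are the sampling argument (Proposition \ref{p:sample}) and the moment bound (Lemma \ref{l:holder}), along with the criterion that it yields.

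Section \ref{s:results} states the results. In Section \ref{s:proofs} we deduce them from a local law and a comparison estimate. The comparison estimate is proved in Section \ref{s:compare} and the local law in Section \ref{s:local}. Section \ref{s:fixed}, which involves no matrices, treats the limiting equations.

\section{Results}\label{s:results}

Throughout, $\alpha\in(0,2)$ is fixed and $\beta=\alpha/2$. We denote the open upper and right half planes by $\HH$ and $\KK$, and all complex powers are principal.

\begin{definition}\label{d:levy}
Let $\mathfrak z$ be a symmetric real random variable with $\lim_{x\to\infty}x^\alpha\,\P[|\mathfrak z|>x]=1$. An \emph{$\alpha$-L\'evy matrix} is an $N\times N$ symmetric matrix $\bH$ whose entries $\{H_{ij}\}_{i\le j}$ are independent copies of $N^{-1/\alpha}\mathfrak z$.
\end{definition}

This includes the matrices of \cite{ALY}. There $\mathfrak z=Z+J$ is symmetric, $Z$ is a stable law normalized so that $\P[|Z|>x]\sim x^{-\alpha}$, and $\E J^2<\infty$. Since $\P[|J|>\varepsilon x]=o(x^{-\alpha})$ for each $\varepsilon>0$, the variables $\mathfrak z$ and $Z$ have the same tail asymptotics, however $J$ depends on $Z$.

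Let $\KK_\beta=\{y\ne0:|\arg y|<\pi\beta/2\}$. For $s>0$, $z\in\overline\HH$, and $y\in\KK_\beta$, set
\begin{equation}\label{e:phi}
\phi_s(z,y)=\frac1{\Gamma(s)}\int_0^\infty u^{s-1}\exp\big(\ii uz-\Gamma(1-\beta)u^\beta y\big)\,du .
\end{equation}
The following lemma is proved in Section \ref{s:scalar}.

\begin{lem}\label{l:scalar}
For each $z\in\overline\HH$, the equation $y=\phi_\beta(z,y)$ has a unique solution $y(z)\in\KK_\beta$, and it is continuous in $z$. The function $m_\alpha(z)=\ii\phi_1(z,y(z))$ satisfies $\Im m_\alpha>0$ on $\overline\HH$.
\end{lem}

The function $m_\alpha$ is the Stieltjes transform of the limiting spectral measure of $\bH$ \cite{BAG,BCC}. The density of this measure is therefore $\varrho_\alpha(E)=\pi^{-1}\Im m_\alpha(E)>0$.

We write $\bW$ for an $N\times N$ GOE matrix, whose entries have variances $(1+\one_{i=j})/N$. Its limiting spectral density at $0$ is $1/\pi$.

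\begin{definition}\label{d:univ}
For a random symmetric matrix $\bM$ with eigenvalues $\lambda_1,\dots,\lambda_N$, a function $F\in C_c^\infty(\R^q)$, and numbers $E\in\R$ and $\rho>0$, let
\[
\cC_{\bM}(F;E,\rho)=\E\sum_{i_1,\dots,i_q\text{ distinct}}F\big(N\rho(\lambda_{i_1}-E),\dots,N\rho(\lambda_{i_q}-E)\big).
\]
The correlation functions of $\bM=\bM_N$ are \emph{universal at $E$ with density $\rho=\rho_N$} if, for all $q$ and $F$,
\[
\lim_{N\to\infty}\big(\cC_{\bM}(F;E,\rho)-\cC_{\bW}(F;0,1/\pi)\big)=0 .
\]
\end{definition}

If the symmetrized eigenvalue distribution has $q$-point marginal density $p^{(q)}$, then $\cC_\bM(F;E,\rho)$ equals $(1+O(N^{-1}))\rho^{-q}\int F(\mathbf a)p^{(q)}(E+\mathbf a/(N\rho))\,d\mathbf a$. So this is the usual notion of fixed energy universality, as in \cite{LSY,ALY}.\footnote{The normalizing factors $\rho^{-q}$ are displayed in \cite{LSY} and must be understood in \cite{ALY}.} It is classical that $\cC_\bW(F;0,1/\pi)$ is bounded in $N$ \cite{Meh}.

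\begin{thm}\label{t:12}
Let $\alpha\in[1,2)$, let $\bH$ be an $\alpha$-L\'evy matrix, and let $K\subset\R$ be compact.
\begin{enumerate}
\item For every $D>0$ there is a constant $C$ such that, with probability at least $1-CN^{-D}$, every unit eigenvector $\bu$ of $\bH$ with eigenvalue in $K$ satisfies
\[
\|\bu\|_\infty\le(\log N)^{17/\alpha}N^{-1/2}.
\]
\item For every $E\in K$, the correlation functions of $\bH$ are universal at $E$ with density $\varrho_\alpha(E)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{t:02}
For every $\alpha\in(0,2)$ there is a constant $c=c(\alpha)>0$ such that both conclusions of Theorem \ref{t:12} hold for $\alpha$-L\'evy matrices with $K=[-c,c]$.
\end{thm}

We add two comments. First, these statements contain the two main theorems of \cite{ALY}. Those exclude $\alpha=1$ and $E=0$ from Theorem \ref{t:12}, exclude a countable set of $\alpha$ from Theorem \ref{t:02}, and have $N^\varepsilon$ in place of the logarithmic factor. Second, we prove both conclusions on an explicit set of energies $\cI_\alpha$, defined below. For $\alpha<1$ we do not claim that this set extends to the mobility edge.

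\section{Proofs of Delocalization and Bulk Universality}\label{s:proofs}

Here we prove Theorems \ref{t:12} and \ref{t:02}, deferring Lemma \ref{l:set}, Theorem \ref{t:local}, and Proposition \ref{p:compare} to later sections.

We assume from now on that $N$ is large. Constants $c,C>0$ may depend on the ensemble and on other fixed data, but not on $N$, $z$, or matrix indices. A family of events holds \emph{with overwhelming probability} if, for every $D$, each of them has probability at least $1-C_DN^{-D}$, with $C_D$ uniform over the family. We write $z=E+\ii\eta$, and $m_\bM(z)$ for the normalized trace of $(\bM-z)^{-1}$. We also fix
\begin{equation}\label{e:L}
L=\big\lceil(\log N)^{4/\alpha}\big\rceil,\qquad\eta_*=\frac{L^7}{N},\qquad\text{so that}\quad L\ge L^\beta\ge(\log N)^2 .
\end{equation}

\subsection{The Local Law}

For $0<s<\alpha$, define
\begin{equation}\label{e:Bs}
B_s=\left(\frac{\Gamma(1+p/\beta)}{\Gamma(1+p)\,\Gamma(1-\beta)^{p/\beta}}\right)^{1-s/\alpha},\qquad\text{where}\quad p=\frac{\alpha s}{2(\alpha-s)},
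\end{equation}
and
\[
\Delta_s(z)=\Re\phi_s\big(z,y(z)\big)-B_s\cos\frac{\pi s}2 .
\]
Let $\cI_\alpha$ be the set of $E\in\R$ such that $\Delta_s(E)>0$ for some $s\in(0,1]\cap(0,\alpha)$. The next lemma is proved in Section \ref{s:set}.

\begin{lem}\label{l:set}
The set $\cI_\alpha$ is open and contains $0$. If $\alpha\ge1$, then $\cI_\alpha=\R$.
\end{lem}

We state the local law for a class of ensembles that includes all those used in the comparison.

\begin{definition}\label{d:adm}
A sequence of $N\times N$ real symmetric random matrices $\bH$ is \emph{admissible} if the following hold. The entries $\{H_{ij}\}_{i\le j}$ are independent. The diagonal entries share a common law and tend to $0$ in probability. The off-diagonal entries share a common symmetric law, and
\begin{equation}\label{e:adm}
\sup_{x\ge N^{-1/4}}\Big|Nx^\alpha\,\P\big[|H_{12}|>x\big]-1\Big|\to0,\qquad N\,\E\big[H_{12}^2\wedge N^{-1/2}\big]\to0 .
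\end{equation}
\end{definition}

Let $\bH^{ij}(x)$ denote the matrix $\bH$ with its $(i,j)$ and $(j,i)$ entries replaced by $x\in\R$.

\begin{thm}\label{t:local}
Let $\bH$ be admissible, let $K\subset\cI_\alpha$ be compact, and set $\cD=\{E+\ii\eta:E\in K,\ \eta_*\le\eta\le10\}$.
\begin{enumerate}
\item For each fixed $\kappa>0$, with overwhelming probability,
\[
\sup_{z\in\cD}\big|m_\bH(z)-m_\alpha(z)\big|\le\kappa,\qquad\sup_{z\in\cD}\max_j\big|(\bH-z)^{-1}_{jj}\big|\le2L .
\]
\item The bound $\big|(\bH^{ij}(x)-z)^{-1}_{ii}\big|\le L$ holds with overwhelming probability, uniformly over deterministic $z\in\cD$, $x\in\R$, and $i,j\in[1,N]$.
\end{enumerate}
\end{thm}

\subsection{Adding a Gaussian Component}

Let $\bH$ be an $\alpha$-L\'evy matrix, and let $\bW$ be independent of it. Define
\begin{equation}\label{e:V}
X_{ij}=H_{ij}\one_{|H_{ij}|>N^{-1/2}},\qquad t=N\,\E\big[H_{12}^2\one_{|H_{12}|\le N^{-1/2}}\big],\qquad\bV=\bX+t^{1/2}\bW .
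\end{equation}

\begin{lem}\label{l:adm}
We have $t\sim\frac{\alpha}{2-\alpha}N^{\beta-1}$, and the matrices $\bH$, $\bX$, and $\bV$ are admissible.
\end{lem}

\begin{proof}
We have $N\P[|H_{12}|>x]\le Cx^{-\alpha}$ for all $x>0$, and $Nx^\alpha\P[|H_{12}|>x]\to1$ uniformly for $x\ge N^{-1/2}$. This gives \eqref{e:adm} for $\bH$ and $\bX$. Integration by parts gives $\E[\mathfrak z^2\one_{|\mathfrak z|\le T}]\sim\frac\alpha{2-\alpha}T^{2-\alpha}$, and the choice $T=N^{1/\alpha-1/2}$ yields the asymptotics of $t$.

Let $\gamma=t^{1/2}W_{12}$. For $x\ge N^{-1/4}$ we have $\P[|\gamma|>xN^{-1/8}]\le2\exp(-x^2N^{3/4}/2)$, which is $o(N^{-1}x^{-\alpha})$ uniformly in $x$. Hence the first condition in \eqref{e:adm} passes from $\bX$ to $\bV$. So does the second, since $N\E\gamma^2=t\to0$. The remaining conditions are clear.
\end{proof}

For a deterministic symmetric matrix $\bM$, let $m_\fc:\HH\to\HH$ be the analytic solution of
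\begin{equation}\label{e:fc}
m_\fc(z)=m_\bM\big(z+tm_\fc(z)\big),
\end{equation}
and let $\rho_\fc(E)=\pi^{-1}\lim_{\eta\downarrow0}\Im m_\fc(E+\ii\eta)$. This is the density of the free convolution of the spectral measure of $\bM$ with a semicircle law \cite{Bia}. We use the following case of the main theorem of \cite{LSY}. It is stated there for diagonal $\bM$, which is no restriction because $\bW$ is orthogonally invariant.

\begin{prop}[{\cite[Theorem 2.2]{LSY}}]\label{p:lsy}
Fix $E\in\R$ and $\sigma,c,C>0$, and suppose that $N^{2\sigma-1}\le t\le N^{-3\sigma}$. Let $\bM=\bM_N$ be deterministic symmetric matrices such that $\|\bM\|\le N^C$ and
\[
c\le\Im m_\bM(z)\le C\qquad\text{whenever}\quad|\Re z-E|\le N^{-\sigma},\quad N^{\sigma-1}\le\Im z\le10 .
\]
Then the correlation functions of $\bM+t^{1/2}\bW$ are universal at $E$ with density $\rho_\fc(E)$.
\end{prop}

\begin{prop}\label{p:V}
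For each $E\in\cI_\alpha$, the correlation functions of $\bV$ are universal at $E$ with density $\varrho_\alpha(E)$.
\end{prop}

\begin{proof}
Fix $q$, $F$, and a compact neighborhood $K\subset\cI_\alpha$ of $E$. Apply Theorem \ref{t:local} to $\bX$, and bound $\|\bX\|$ by a union bound over the entries. By a diagonal argument, there are $\kappa_N\to0$ and $C>0$ such that, with probability at least $1-N^{-q-1}$, the matrix $\bM=\bX$ satisfies
\begin{equation}\label{e:goodX}
\|\bM\|\le N^C,\qquad\sup_{z\in\cD}|m_\bM(z)-m_\alpha(z)|\le\kappa_N .
\end{equation}
The complementary event contributes $O(N^{-1})$ to $\cC_\bV(F;E,\varrho_\alpha(E))$. It therefore suffices to prove the claim for $\bM+t^{1/2}\bW$, where $\bM=\bM_N$ is an arbitrary deterministic sequence satisfying \eqref{e:goodX}. By Lemmas \ref{l:scalar} and \ref{l:adm}, Proposition \ref{p:lsy} applies to this sequence with $\sigma=\min\{\beta,1-\beta\}/4$.

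We next show that $\rho_\fc(E)\to\varrho_\alpha(E)$. For $0<\eta\le1$, let $\omega(\eta)=E+\ii\eta+tm_\fc(E+\ii\eta)$. The imaginary part of \eqref{e:fc} gives $N^{-1}\Tr|\bM-\omega|^{-2}\le t^{-1}$, so $|m_\fc|\le t^{-1/2}$ by the Cauchy--Schwarz inequality. Thus $|\omega(\eta)-E-\ii\eta|\le t^{1/2}\le N^{-\sigma}$. If $\Im\omega(\eta)=N^{\sigma-1}$ for some $\eta$, then $N^{\sigma-1}\ge t\Im m_\bM(\omega(\eta))\ge ct$, which is false. Since $\Im\omega(1)\ge1$, continuity shows that $\omega(\eta)\in\cD$ for all $\eta\in(0,1]$. Hence $|m_\fc(E+\ii\eta)-m_\alpha(\omega(\eta))|\le\kappa_N$. Letting $\eta\downarrow0$ and using the continuity of $m_\alpha$, we obtain $\rho_\fc(E)\to\varrho_\alpha(E)$.

Consequently $|F(\varrho_\alpha(E)\mathbf a)-F(\rho_\fc(E)\mathbf a)|\le o(1)F_1(\rho_\fc(E)\mathbf a)$ for some fixed nonnegative $F_1\in C_c^\infty(\R^q)$. Proposition \ref{p:lsy}, applied to $F$ and $F_1$, completes the proof.
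\end{proof}

\subsection{Proofs of Theorems \ref{t:12} and \ref{t:02}}

The last ingredient is the following comparison.

\begin{prop}\label{p:compare}
Fix $E\in\cI_\alpha$ and $f_1,\dots,f_q\in C_c^\infty(\R)$, and let $\Phi(\bM)=\prod_{l=1}^q\Tr f_l\big(N(\bM-E)\big)$. Then
\[
\big|\E\Phi(\bH)-\E\Phi(\bV)\big|\le CL^{36q}N^{\beta-1}.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{t:12} and \ref{t:02}]
By Lemma \ref{l:set}, it suffices to prove both conclusions for any compact $K\subset\cI_\alpha$. Let $\bu$ be a unit eigenvector of $\bH$ with eigenvalue $\lambda\in K$. On the event of Theorem \ref{t:local}(1), the spectral theorem gives
\[
u_j^2\le\eta_*\Im(\bH-\lambda-\ii\eta_*)^{-1}_{jj}\le2L^8/N .
\]
This proves the first conclusion.

For the second, fix $E\in K$ and abbreviate $\cC_\bM(F)=\cC_\bM(F;E,\varrho_\alpha(E))$. Suppose first that $F$ is a product of $q$ functions in $C_c^\infty(\R)$. By inclusion--exclusion over coinciding indices, the sum in Definition \ref{d:univ} is a fixed linear combination of functionals $\Phi$ as in Proposition \ref{p:compare}. Hence $\cC_\bH(F)-\cC_\bV(F)\to0$. Taking $F$ nonnegative and using Proposition \ref{p:V}, we see that the positive measures $\cC_\bH$ and $\cC_\bV$ are bounded on compact sets, uniformly in $N$. A general $F\in C_c^\infty(\R^q)$ is a uniform limit of linear combinations of products supported in a fixed cube. So $\cC_\bH(F)-\cC_\bV(F)\to0$ for all $F$, and Proposition \ref{p:V} gives the second conclusion.
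\end{proof}

\section{Comparison Results}\label{s:compare}

In this section we prove Proposition \ref{p:compare}, assuming Theorem \ref{t:local}. For $\theta\in[0,1]$, let $\bH_\theta$ be the symmetric matrix whose upper triangular entries are independent, the $(i,j)$ entry having the law of $H_{ij}$ with probability $\theta$ and that of $V_{ij}$ otherwise. For every sequence $\theta_N$, the ensemble $\bH_{\theta_N}$ is admissible. Choosing a worst sequence, we see that Theorem \ref{t:local} holds for $\bH_\theta$ uniformly in $\theta$.

Set $g_{ij}(x)=\E\Phi\big(\bH_\theta^{ij}(x)\big)$. Since the law of each entry is affine in $\theta$,
\begin{equation}\label{e:russo}
\frac{d}{d\theta}\E\Phi(\bH_\theta)=\sum_{i\le j}\big(\E g_{ij}(H_{ij})-\E g_{ij}(V_{ij})\big).
\end{equation}

\subsection{Bounds on Derivatives}

\begin{lem}\label{l:deriv}
For $0\le d\le4$, we have $|g_{ij}^{(d)}(x)|\le CL^{36q}$, uniformly in $x\in\R$, $\theta$, $i$, and $j$.
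\end{lem}

\begin{proof}
Fix $x,\theta,i,j$ and one of the functions $f=f_l$. Let $\bM=\bH_\theta^{ij}(x)$, with eigenvalues $\lambda_e$ and orthonormal eigenvectors $\bu_e$, and let $\bG(z)=(\bM-z)^{-1}$. Put $\eta_h=2^h\eta_*$ for $0\le h\le h_0$, where $\eta_{h_0}\in[1,2)$. By Theorem \ref{t:local}, with overwhelming probability,
\begin{equation}\label{e:goodM}
\Im m_{\bH_\theta}(E+\ii\eta_*)\le C,\qquad|G_{aa}(E+\ii\eta_h)|\le L\quad\text{for $a\in\{i,j\}$ and $0\le h\le h_0$}.
\end{equation}
We claim that, on this event, $\Tr f(N(\bM-E))$ and its first four derivatives in $x$ are $O(L^{36})$.

By the first bound in \eqref{e:goodM}, $\bH_\theta$ has $O(L^7)$ eigenvalues within $\eta_*$ of $E$. The same holds for $\bM$, which differs from $\bH_\theta$ by a matrix of rank at most two. This bounds the trace itself.

For the derivatives, take a compactly supported almost analytic extension $\tilde f$ of $f$ with $|\bar\partial\tilde f(w)|\le C|\Im w|^5$. The Helffer--Sj\"ostrand formula reads
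\begin{equation}\label{e:HS}
\Tr f\big(N(\bM-E)\big)=\frac1\pi\int_\C\bar\partial\tilde f(w)\,m_\bM(E+w/N)\,d^2w .
\end{equation}
For real $\lambda$, and $w$ in the support of $\tilde f$, we have
\[
\frac1{|\lambda-E-w/N|}\le\frac{CL^7}{|\Im w|}\cdot\frac1{|\lambda-E-\ii\eta_*|}\le\frac{CL^7}{|\Im w|}\bigg(1+4\sum_{h=0}^{h_0}\Im\frac1{\lambda-E-\ii\eta_h}\bigg).
\]
The first inequality is the triangle inequality. The second follows by considering the least $h$, if there is one, with $|\lambda-E|\le\eta_h$. Set $z=E+w/N$. Since $h_0\le L$, \eqref{e:goodM} gives $\sum_eu_e(a)^2/|\lambda_e-z|\le CL^9/|\Im w|$ for $a\in\{i,j\}$. By the Cauchy--Schwarz inequality, for $a,b\in\{i,j\}$,
\[
|G_{ab}(z)|\le\frac{CL^9}{|\Im w|},\qquad\frac1N\big|(\bG(z)^2)_{ab}\big|\le\frac{CL^9}{|\Im w|^2}.
\]
For $d\ge1$, the derivative $\partial_x^dm_\bM(z)$ is a sum of boundedly many products of one factor $N^{-1}(\bG^2)_{ab}$ and $d-1$ factors $G_{a'b'}$, with all indices in $\{i,j\}$. It is thus $O(L^{9d}|\Im w|^{-d-1})$, and \eqref{e:HS} gives the claim.

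The same computation with the trivial bound $\|\bG(z)\|\le N/|\Im w|$ shows that these quantities are always $O(N^5)$. So the complement of \eqref{e:goodM} is negligible, and the lemma follows from the product rule.
\end{proof}

\subsection{Proof of Proposition \ref{p:compare}}

Fix $i<j$, and write $g=g_{ij}$ and $A=L^{36q}$. The variable $Y=H_{ij}-X_{ij}$ is symmetric, with $\E Y^2=t/N$ and $\E Y^4\le t/N^2$. At most one of $X_{ij}$ and $Y$ is nonzero, so $g(H_{ij})-g(X_{ij})=g(Y)-g(0)$. Moreover, $V_{ij}-X_{ij}$ is a centered Gaussian of variance $t/N$, independent of $X_{ij}$. Taylor's theorem and Lemma \ref{l:deriv} give
\begin{align*}
\E g(H_{ij})-\E g(X_{ij})&=\frac t{2N}\,g''(0)+O(AtN^{-2}),\\
\E g(V_{ij})-\E g(X_{ij})&=\frac t{2N}\,\E g''(X_{ij})+O(AtN^{-2}).
\end{align*}
Since $X_{ij}$ is symmetric, $|\E g''(X_{ij})-g''(0)|\le CA\,\E[X_{ij}^2\wedge1]\le CA/N$. Hence each off-diagonal term in \eqref{e:russo} is $O(AtN^{-2})$. For $i=j$, expanding to second order shows that both differences above are $O(At/N)$. Thus \eqref{e:russo} is $O(At)$. Integrating over $\theta$ and applying Lemma \ref{l:adm} proves the proposition. \qed

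\section{Local Law on the Optimal Scale}\label{s:local}

In this section we prove Theorem \ref{t:local}, assuming Proposition \ref{p:solutions} below. Throughout, $\bH$ is admissible, $z\in\cD$, and $k=L^5$.

\subsection{Identities and Estimates}

We begin with three consequences of admissibility.

\begin{lem}\label{l:entries}
\begin{enumerate}
\item Uniformly in $x\ge N^{-1/4}$, we have $N\E[H_{12}^2\wedge x^2]\le Cx^{2-\alpha}+o(1)$.
\item For $\lambda\in\overline\KK$, let $\psi_N(\lambda)=N\E[1-e^{-\lambda H_{12}^2}]$. Then $|\psi_N(\lambda)|\le C(1+|\lambda|)$, and $\psi_N(\lambda)\to\Gamma(1-\beta)\lambda^\beta$ locally uniformly.
\item If $1\le|u|\le N^{1/4}$, then $|\E e^{\ii uH_{12}}|\le\exp(-c|u|^\alpha/N)$.
\end{enumerate}
\end{lem}

\begin{proof}
The first statement follows by integrating the tail in \eqref{e:adm}. Together with \eqref{e:adm}, it shows that the finite measures $(u\wedge1)N\P[H_{12}^2\in du]$ on $[0,\infty)$ converge weakly to $(u\wedge1)\beta u^{-\beta-1}du$. The function $(1-e^{-\lambda u})/(u\wedge1)$ is jointly continuous and bounded by $2+|\lambda|$, and
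\begin{equation}\label{e:levy}
\int_0^\infty(1-e^{-\lambda u})\beta u^{-\beta-1}\,du=\Gamma(1-\beta)\lambda^\beta .
\end{equation}
This gives the second statement. For the third, the characteristic function equals $\E\cos(uH_{12})$, which is positive because $\P[|uH_{12}|>1]=o(1)$. By \eqref{e:adm}, we also have $1-\E\cos(uH_{12})\ge(1-\cos1)\P[1<|uH_{12}|\le2]\ge c|u|^\alpha/N$.
\end{proof}

For an $n\times n$ real symmetric matrix $\bM$, define
\[
\bR=-\ii(\bM-z)^{-1},\qquad\mu_\bM=\mu_\bM^z=\frac1n\sum_{j=1}^n\delta_{R_{jj}} .
\]
The matrix $\Re\bR=\Im(\bM-z)^{-1}$ is positive definite, and $\|\bR\|\le1/\eta$. So $\mu_\bM$ is a probability measure on $\KK$. We write $\mu(f)=\int f(\zeta)\,\mu(d\zeta)$; in particular, $m_\bM(z)=\ii\mu_\bM(\zeta)$.

Let $\bM^{(i)}$ be the minor without row and column $i$, let $\bR^{(i)}$ be the corresponding matrix, and let $\bx=(M_{ij})_{j\ne i}$. The Schur complement formula and the Ward identity \cite{EY} give
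\begin{equation}\label{e:schur}
R_{ii}=\frac1{\ii M_{ii}-\ii z+\bx^{\mathsf T}\bR^{(i)}\bx},\qquad R_{jj}-R_{jj}^{(i)}=\frac{R_{ij}^2}{R_{ii}},\qquad\sum_j|R_{ij}|^2=\frac{\Re R_{ii}}\eta .
\end{equation}
The last two identities imply $\sum_{j\ne i}|R_{jj}-R_{jj}^{(i)}|\le1/\eta$. Let $d_1(\mu,\mu')=\sup|\mu(f)-\mu'(f)|$, with the supremum over $1$-Lipschitz $f$, be the Wasserstein distance. Since $|R_{jj}|\le1/\eta$, we obtain $d_1(\mu_\bM,\mu_{\bM^{(i)}})\le3/((n-1)\eta)$. Hence, if $\bM$ is $N\times N$ and $\bM'$ is obtained by deleting at most $k$ rows and the corresponding columns, then
\begin{equation}\label{e:minor}
d_1(\mu_\bM,\mu_{\bM'})\le\frac{6k}{N\eta}\le\frac6{L^2}.
\end{equation}

\subsection{An Approximate Fixed Point Equation}

For a deterministic $n\times n$ matrix $\bM$ with $n<N$, let $\nu_\bM$ be the law of
\begin{equation}\label{e:nu}
\big(\ii x_0-\ii z+\bx^{\mathsf T}\bR\bx\big)^{-1},
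\end{equation}
where $x_0$ is a copy of $H_{11}$, the entries of $\bx\in\R^n$ are copies of $H_{12}$, and all of these are independent. This is the law of the new diagonal entry when a fresh row and column are attached to $\bM$. For an $N\times N$ matrix $\bM$, let $\bM^{[r]}$ be the minor without the first $r$ rows and columns, and set $\bar\nu_\bM=k^{-1}\sum_{r=1}^k\nu_{\bM^{[r]}}$.

\begin{prop}\label{p:sample}
If $f:\overline\KK\to[-1,1]$ is $1$-Lipschitz, then
\[
\P\Big[\big|\mu_\bH(f)-\bar\nu_\bH(f)\big|>8L^{-2}\Big]\le4e^{-L/8}.
\]
\end{prop}

\begin{proof}
For $1\le r\le k$, let $\zeta_r$ be the top left entry of $-\ii(\bH^{[r-1]}-z)^{-1}$. We compute the conditional mean of $f(\zeta_r)$ in two filtrations.

First, $\zeta_r$ is a function of $\bH^{[r-1]}$, and \eqref{e:schur} gives $\E[f(\zeta_r)\,|\,\bH^{[r]}]=\nu_{\bH^{[r]}}(f)$. So the variables $f(\zeta_r)-\nu_{\bH^{[r]}}(f)$, taken in the order $r=k,k-1,\dots,1$, are martingale differences.

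Second, the law of $\bH$ is invariant under simultaneous permutations of rows and columns. We may thus realize $H_{ab}=\widetilde H_{\pi(a)\pi(b)}$, where $\widetilde\bH$ is a copy of $\bH$ and $\pi$ is an independent uniform permutation. Let $\mathcal F_r$ be generated by $\widetilde\bH$ and $\pi(1),\dots,\pi(r)$. Then $\zeta_r$ is $\mathcal F_r$-measurable and $\mu_{\bH^{[r-1]}}$ is $\mathcal F_{r-1}$-measurable. Given $\mathcal F_{r-1}$, the index $\pi(r)$ is uniform among those that remain, so $\E[f(\zeta_r)\,|\,\mathcal F_{r-1}]=\mu_{\bH^{[r-1]}}(f)$. Thus the variables $f(\zeta_r)-\mu_{\bH^{[r-1]}}(f)$, taken in the order $r=1,\dots,k$, are also martingale differences.

All of these differences are bounded by $2$. By Azuma's inequality, each of the two averages over $r$ exceeds $L^{-2}$ in absolute value with probability at most $2\exp(-kL^{-4}/8)=2e^{-L/8}$. Subtracting the two averages and using \eqref{e:minor} proves the proposition.
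\end{proof}

\subsection{A Lower Bound for Quadratic Forms}

We say that a probability measure $\mu$ on $\overline\KK$ is \emph{$\delta$-spread} if
\[
\mu\big(\{\delta\le\Re\zeta\le1/\delta\}\big)\ge\delta .
\]
This is the property that will be propagated from each scale to the next.

\begin{lem}\label{l:ball}
Fix $\delta>0$. Let $\bM$ be a deterministic $n\times n$ matrix, with $N/2\le n<N$, such that $\mu_\bM$ is $\delta$-spread, and let $\bA=\Re\bR$. Let $\bx\in\R^n$ have independent entries, all but at most one of which have the law of $H_{12}$. Then there are $c,C>0$, independent of $\bM$ and of the exceptional entry, such that
\[
\P\big[\bx^{\mathsf T}\bA\bx<1/u\big]\le C\exp(-cu^\beta)\qquad\text{for }1\le u\le L .
\]
\end{lem}

\begin{proof}
Let $\mathbf g$ be a standard Gaussian vector independent of $\bx$, and let $\mathbf v=\bA^{1/2}\mathbf g$. By Markov's inequality,
\[
\P\big[\bx^{\mathsf T}\bA\bx<1/u\big]\le2\,\E\exp\Big(-\frac u2\bx^{\mathsf T}\bA\bx\Big)=2\,\E_{\mathbf g}\prod_{j=1}^n\E_{\bx}\exp\big(\ii u^{1/2}v_jx_j\big).
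\]
Let $\chi(v)=\max\{0,1-||v|-2|\}$, which is $1$-Lipschitz and supported on $1\le|v|\le3$, and let $\Xi=N^{-1}\sum_j\chi(v_j)$. We apply Lemma \ref{l:entries}(3) to the nonexceptional factors with $\chi(v_j)>0$ and bound the others by $1$. The product is then at most $\exp(-cu^\beta(\Xi-N^{-1}))$ in absolute value.

The variance of $v_j$ is $A_{jj}$, which lies in $[\delta,1/\delta]$ for at least $\delta n$ indices. Thus $\E\Xi\ge2c_1$ for some $c_1=c_1(\delta)>0$. As a function of $\mathbf g$, $\Xi$ is Lipschitz with constant $N^{-1/2}\|\bA\|^{1/2}\le(N\eta)^{-1/2}$. Gaussian concentration gives $\P[\Xi<c_1]\le\exp(-c_1^2N\eta/2)$. Since $N\eta\ge L^7\ge u^\beta$, the lemma follows.
\end{proof}

\subsection{Convergence to Fixed Points}

Let $\{\xi_j\}$ be a Poisson process on $(0,\infty)$ with intensity $\beta u^{-\beta-1}du$. Given a probability measure $\mu$ on $\overline\KK$ with finite first moment, let $\zeta_1,\zeta_2,\dots$ be independent samples from $\mu$, independent of $\{\xi_j\}$, and set $\Sigma=\sum_j\xi_j\zeta_j$. Campbell's formula and \eqref{e:levy} show that this sum converges absolutely almost surely, and that
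\begin{equation}\label{e:campbell}
\E e^{-\ell(\Sigma)}=\exp\big(-\Gamma(1-\beta)\,\mu(\ell(\zeta)^\beta)\big)
\end{equation}
for every real linear map $\ell:\C\to\C$ with $\ell(\overline\KK)\subset\overline\KK$.

Let $z\in\overline\HH$. If $\Im z>0$ or $\mu(\KK)>0$, then $-\ii z+\Sigma\in\KK$ almost surely. In that case we denote the law of $(-\ii z+\Sigma)^{-1}$ by $T_z\mu$. A \emph{nondegenerate solution at $z$} is a probability measure $\mu$ on the open half plane $\KK$, with finite first moment, such that $T_z\mu=\mu$. The following proposition is proved in Section \ref{s:holder}.

\begin{prop}\label{p:solutions}
Let $K\subset\cI_\alpha$ be compact. There is $\delta>0$ such that every nondegenerate solution $\mu$ at any $z\in K+\ii[0,10]$ is $2\delta$-spread and satisfies $\ii\mu(\zeta)=m_\alpha(z)$.
\end{prop}

We fix this $\delta$ for the rest of the section. The next lemma identifies the limit of \eqref{e:nu}.

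\begin{lem}\label{l:limit}
Along a sequence of $N$, let $z_N\in\cD$ converge to $z$. Let $\bM=\bM_N$ be deterministic matrices of size $n\in[N-k,N-1]$ such that $\mu_\bM^{z_N}\to\mu$ in $d_1$. If $\Im z>0$ or $\mu(\KK)>0$, then $\nu_\bM\to T_z\mu$ weakly.
\end{lem}

\begin{proof}
Write $\eta_N=\Im z_N$. Since $x_0\to0$ in probability and inversion is continuous away from $0$, it suffices to show that $\bx^{\mathsf T}\bR\bx\to\Sigma$ in law.

Fix $b\ge1$, and let $\tilde x_j=x_j\one_{|x_j|\le b}$. By \eqref{e:adm}, $\tilde\bx=\bx$ with probability at least $1-2b^{-\alpha}$. By symmetry, Lemma \ref{l:entries}(1), and the Ward identity,
\[
\E\bigg|\sum_{j\ne l}\tilde x_jR_{jl}\tilde x_l\bigg|^2=2\big(\E\tilde x_1^2\big)^2\sum_{j\ne l}|R_{jl}|^2\le\frac{C_b\,\mu_\bM(\Re\zeta)}{N\eta_N}\to0 .
\]
Since $b$ is arbitrary, the off-diagonal part of $\bx^{\mathsf T}\bR\bx$ tends to $0$ in probability.

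For the diagonal part, let $\ell:\C\to\ii\R$ be real linear. Then
\[
\E\exp\bigg(-\ell\Big(\sum_jx_j^2R_{jj}\Big)\bigg)=\prod_{j=1}^n\bigg(1-\frac{\psi_N(\ell(R_{jj}))}N\bigg).
\]
By Lemma \ref{l:entries}(2), the terms $\psi_N(\ell(R_{jj}))/N$ are uniformly $O(1/(N\eta_N))$, and the sum of their absolute values is bounded. Convergence in $d_1$ makes $|\zeta|$ uniformly integrable, so the same lemma shows that their sum tends to $\Gamma(1-\beta)\mu(\ell(\zeta)^\beta)$. The product therefore tends to \eqref{e:campbell}, and L\'evy's continuity theorem concludes the proof.
\end{proof}

Fix a sequence $f_1,f_2,\ldots:\overline\KK\to[-1,1]$ of $1$-Lipschitz functions that separates probability measures. The following statement is deterministic.

\begin{lem}\label{l:close}
Fix $B,\kappa>0$, and let $N$ be sufficiently large. Suppose that $z\in\cD$ and an $N\times N$ real symmetric matrix $\bM$ satisfy the following conditions.
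\begin{enumerate}
\item Either $\eta\ge1$, or $\mu_\bM$ is $(\delta/2)$-spread.
\item We have $\mu_\bM(|\zeta|^2)\le B$.
\item We have $|\mu_\bM(f_l)-\bar\nu_\bM(f_l)|\le8L^{-2}$ for all $l\le N$.
\end{enumerate}
Then $\mu_\bM$ is $\delta$-spread and $|m_\bM(z)-m_\alpha(z)|\le\kappa$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples $(z_N,\bM_N)$ for infinitely many $N$. By (2), we may pass to a subsequence along which $z_N\to z\in K+\ii[0,10]$ and $\mu_{\bM_N}\to\mu$ in $d_1$. By (1), either $\Im z\ge1$ or $\mu(\KK)>0$.

By \eqref{e:minor}, Lemma \ref{l:limit} applies to $\bM_N^{[r_N]}$ for any choice of $r_N\in[1,k]$. Hence $\bar\nu_{\bM_N}(f_l)\to(T_z\mu)(f_l)$ for each $l$, and (3) gives $\mu=T_z\mu$. So $\mu$ is a nondegenerate solution. By Proposition \ref{p:solutions}, $m_{\bM_N}(z_N)\to m_\alpha(z)$, and $\mu$ gives mass at least $2\delta$ to the open strip $\{\delta<\Re\zeta<1/\delta\}$. As $m_\alpha$ is continuous, both conclusions hold for large $N$ in the subsequence. This is a contradiction.
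\end{proof}

\subsection{Proof of Theorem \ref{t:local}}

For $z\in\cD$, let $\Omega(z)$ be the event that $\mu_\bH^z$ is $\delta$-spread. Let $\Omega'(z)=\Omega(E+2\ii\eta)$ if $\eta<1$, and let $\Omega'(z)$ be the whole probability space if $\eta\ge1$. Fix $x$, $i$, and $j$. We claim that, outside an event of probability at most $C\exp(-c(\log N)^2)$, the event $\Omega'(z)$ implies that
\begin{equation}\label{e:step}
\Omega(z)\text{ holds},\quad|m_\bH(z)-m_\alpha(z)|\le\frac\kappa2,\quad\max_a\big|(\bH-z)^{-1}_{aa}\big|\le L,\quad\big|(\bH^{ij}(x)-z)^{-1}_{ii}\big|\le L .
\end{equation}

By Proposition \ref{p:sample} and a union bound, we may assume that $\bH$ satisfies condition (3) of Lemma \ref{l:close}. If $\eta\ge1$, then all resolvent entries are bounded by $1$, and the claim follows from that lemma.

Let $\eta<1$. By the spectral theorem, halving $\eta$ changes each $\Im(\bH-z)^{-1}_{aa}$ by a factor in $[1/2,2]$. So on $\Omega'(z)$ the measure $\mu_\bH^z$ is $(\delta/2)$-spread, which is condition (1). By \eqref{e:minor}, on $\Omega'(z)$ every minor $\bH'$ with at most $k$ rows and columns deleted has $\mu_{\bH'}^z$ that is $(\delta/4)$-spread.

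By \eqref{e:schur}, $|R_{aa}|\le1/(\bx^{\mathsf T}(\Re\bR^{(a)})\bx)$, where the row $\bx$ is independent of $\bH^{(a)}$. Condition on $\bH^{(a)}$ and apply Lemma \ref{l:ball} with $u=L$. This shows that the probability that $\mu_{\bH^{(a)}}$ is $(\delta/4)$-spread and $|R_{aa}|>L$ is at most $C\exp(-cL^\beta)$. By \eqref{e:L} and a union bound, we obtain the third statement in \eqref{e:step}. The fourth follows in the same way. Indeed, $\bH^{ij}(x)$ has the same $i$-th minor as $\bH$, and at most one entry of $\bx$ has been changed.

It remains to check condition (2). On $\Omega'(z)$, Lemma \ref{l:ball} gives $\nu_{\bH^{[r]}}(\{|\zeta|>u\})\le C\exp(-cu^\beta)$ for $1\le r\le k$ and $1\le u\le L$. Hence $\bar\nu_\bH(|\zeta|^2\wedge L^2)\le C$. Proposition \ref{p:sample}, applied to $f=L^{-2}(|\zeta|^2\wedge L^2)$, shows that $\mu_\bH(|\zeta|^2\wedge L^2)\le C+8$ outside an event of probability $4e^{-L/8}$. The truncation has no effect, by the third statement in \eqref{e:step}. So condition (2) holds with a fixed $B$, and Lemma \ref{l:close} proves the claim.

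Now fix $z\in\cD$, and let $h_0\ge0$ be the least integer with $2^{h_0}\eta\ge1$. Apply the claim successively at the $O(\log N)$ points $E+\ii2^h\eta$, for $h=h_0,h_0-1,\dots,0$. This shows that \eqref{e:step} holds with overwhelming probability, which proves the second part of the theorem. For the first, take a union bound over an $N^{-3}$-net of $\cD$. The resolvent is $N^2$-Lipschitz on $\cD$ and $m_\alpha$ is uniformly continuous on $K+\ii[0,10]$, so the bounds extend from the net to $\cD$. \qed

\section{Estimates for the Fixed Point Equations}\label{s:fixed}

In this section we prove Lemma \ref{l:scalar}, Proposition \ref{p:solutions}, and Lemma \ref{l:set}. Let $S=\sum_j\xi_j$. This is a positive, unbounded random variable, and $\E e^{-\lambda S}=\exp(-\Gamma(1-\beta)\lambda^\beta)$ for $\lambda\in\overline\KK$ by \eqref{e:campbell}. We will use the identity
\begin{equation}\label{e:gamma}
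v^{-s}=\frac1{\Gamma(s)}\int_0^\infty u^{s-1}e^{-uv}\,du,\qquad v\in\KK,\quad s>0 .
\end{equation}
Together with Fubini's theorem, it gives
\begin{equation}\label{e:rep}
\E S^{-p}=\frac{\Gamma(1+p/\beta)}{\Gamma(1+p)\,\Gamma(1-\beta)^{p/\beta}},\qquad\phi_s(z,y)=\E\big(-\ii z+y^{1/\beta}S\big)^{-s}.
\end{equation}
The second formula holds for $z\in\overline\HH$ and $y\in\KK_\beta$, and extends to $y\in\overline{\KK_\beta}$ if $z\in\HH$. In either case $-\ii z+y^{1/\beta}S\in\KK$.

\subsection{Proof of Lemma \ref{l:scalar}}\label{s:scalar}

Since $\KK_\beta$ is convex, \eqref{e:rep} shows that $\phi_\beta(z,\cdot)$ maps it into itself. By \eqref{e:phi}, this map is holomorphic and
\begin{equation}\label{e:upper}
|\phi_\beta(z,y)|\le\phi_\beta(0,\Re y)=\frac{B_\beta^2}{\Re y},\qquad\text{where}\quad B_\beta^2=\frac1{\Gamma(1+\beta)\Gamma(1-\beta)} .
\end{equation}
In particular it is not the identity. The sector is conformally a disk, so by the Schwarz lemma there is at most one fixed point.

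If $z\in\HH$, then $\phi_\beta(z,\cdot)$ maps the compact convex set $\overline{\KK_\beta}\cap\{|y|\le\eta^{-\beta}\}$ continuously into itself, with values in $\KK_\beta$. So a fixed point exists by Brouwer's theorem.

We next show that, for any $A>0$, the fixed points with $|z|\le A$ lie in a compact subset of $\KK_\beta$. Let $y$ be one of them, and write $w=y^{1/\beta}$ and $v=-\ii z+wS$, so that $y=\E v^{-\beta}$. By \eqref{e:upper}, $|y|\le C$. Hence $|v|\le A+CS$, and
\[
\Re y\ge\cos(\pi\beta/2)\,\E(A+CS)^{-\beta}\ge c .
\]
Suppose that $\arg y\ge0$; the other case is symmetric. Let $\Lambda(re^{\ii\theta})=r\sin(\pi\beta/2-\theta)$, a real linear functional that is positive on $\KK_\beta$. Since $|w|\ge c$, there is a constant $S_0$ such that $S\ge S_0$ implies $|wS|\ge2A$, and thus $\arg v\ge-\pi/6$. Therefore
\[
\Lambda(y)=\E\Lambda(v^{-\beta})\ge c\,\E\big[(A+CS)^{-\beta}\one_{S\ge S_0}\big]\ge c .
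\]
So $y$ stays away from the boundary of the sector, as claimed.

As $\phi_\beta$ is continuous on $\overline\HH\times\KK_\beta$, this compactness gives a fixed point for real $z$. Combined with uniqueness, it also gives the continuity of $y(z)$. Finally, $\Im m_\alpha(z)=\E\Re(-\ii z+y(z)^{1/\beta}S)^{-1}>0$. \qed

\subsection{Proof of Proposition \ref{p:solutions}}\label{s:holder}

The proposition rests on the following lemma. The point of its second part is that the unknown size of $\Re\zeta$ cancels.

\begin{lem}\label{l:holder}
Let $\zeta$ be distributed according to a nondegenerate solution at $z\in\overline\HH$.
\begin{enumerate}
\item For $s>0$, we have $\E\zeta^s=\phi_s(z,y(z))$.
\item For $0<s<\alpha$, we have $\E|\zeta|^s\le B_s$.
\item For $s\in(0,1]\cap(0,\alpha)$, we have $\E(\Re\zeta)^s\ge\Delta_s(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
We realize $\zeta=(-\ii z+\Sigma)^{-1}$, and set $y=\E\zeta^\beta\in\KK_\beta$ and $a=\E(\Re\zeta)^\beta\in(0,\infty)$. By \eqref{e:campbell}, for $u\ge0$,
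\[
\E e^{-u\Sigma}=\exp\big(-\Gamma(1-\beta)u^\beta y\big),\qquad\E e^{-u\Re\Sigma}=\exp\big(-\Gamma(1-\beta)u^\beta a\big).
\]
The first identity and \eqref{e:gamma} give $\E\zeta^s=\phi_s(z,y)$, where the second justifies Fubini's theorem. Taking $s=\beta$ shows that $y=y(z)$, which proves (1).

The second identity says that $\Re\Sigma$ has the law of $a^{1/\beta}S$. Since $\Re\zeta=(\eta+\Re\Sigma)|\zeta|^2$, we have
\[
|\zeta|^s\le(\Re\zeta)^{s/2}(\Re\Sigma)^{-s/2}.
\]
Apply H\"older's inequality with exponents $\alpha/s$ and $\alpha/(\alpha-s)$. With $p$ as in \eqref{e:Bs}, we have $(p/\beta)(1-s/\alpha)=s/\alpha$, and so
\[
\E|\zeta|^s\le a^{s/\alpha}\big(a^{-p/\beta}\,\E S^{-p}\big)^{1-s/\alpha}=\big(\E S^{-p}\big)^{1-s/\alpha}=B_s .
\]
This proves (2).

For $0<s\le1$, we have $\Re(\zeta^s)-\Re\big((\ii\Im\zeta)^s\big)=\int_0^{\Re\zeta}s\Re\big((u+\ii\Im\zeta)^{s-1}\big)\,du\le(\Re\zeta)^s$. Hence
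\[
\Re(\zeta^s)\le|\zeta|^s\cos\frac{\pi s}2+(\Re\zeta)^s .
\]
Taking expectations and using (1) and (2) gives (3).
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:solutions}]
The identity $\ii\mu(\zeta)=m_\alpha(z)$ is Lemma \ref{l:holder}(1) with $s=1$. By compactness, it suffices to find a suitable $\delta$ for all $z$ in a neighborhood of a given $z_0\in K+\ii[0,10]$. Let $Y=\Re\zeta$. We claim that there are $0<s<s'$ such that, for all nondegenerate solutions at such $z$,
\[
\E Y^s\ge c,\qquad\E Y^{s'}\le C .
\]
If $\Im z_0>0$, take $s=1$ and $s'=2$, and use $\E Y=\Im m_\alpha(z)$ and $Y\le1/\eta$. If $z_0\in K$, choose $s$ with $\Delta_s(z_0)>0$ and any $s'\in(s,\alpha)$, and use Lemma \ref{l:holder} and the continuity of $\Delta_s$.

Now H\"older's inequality gives, for $\varepsilon\in(0,1)$,
\[
c\le\E Y^s\le\varepsilon^s+C\varepsilon^{s'-s}+C^{s/s'}\,\P[\varepsilon\le Y\le1/\varepsilon]^{1-s/s'}.
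\]
So $\P[\varepsilon\le Y\le1/\varepsilon]\ge\varepsilon$ for all sufficiently small $\varepsilon$, uniformly over these solutions.
\end{proof}

\subsection{Proof of Lemma \ref{l:set}}\label{s:set}

Each $\Delta_s$ is continuous, so $\cI_\alpha$ is open. By \eqref{e:upper}, $\phi_\beta(0,B_\beta)=B_\beta$, that is, $y(0)=B_\beta$. Hence
\[
\Delta_\beta(0)=B_\beta\Big(1-\cos\frac{\pi\beta}2\Big)>0,
\]
and $0\in\cI_\alpha$.

If $\alpha>1$, we may take $s=1$, and $\Delta_1(E)=\Im m_\alpha(E)>0$ for every $E\in\R$.

If $\alpha=1$, we let $s\uparrow1$. Then $p=s/(2-2s)\to\infty$, and Stirling's formula gives
\[
B_s=\bigg(\frac{\Gamma(1+2p)}{\Gamma(1+p)\,\pi^p}\bigg)^{1-s}\le(Cp)^{p(1-s)}\le\frac{C}{(1-s)^{1/2}} .
\]
Thus $B_s\cos(\pi s/2)\to0$. By dominated convergence in \eqref{e:phi}, $\Delta_s(E)\to\Im m_\alpha(E)>0$ for every $E\in\R$. \qed

\end{document}
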